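\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\title{Yamabe invariant and canonical volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
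\begin{abstract}
We prove that the Yamabe invariant of every smooth complex projective $n$-fold $X$ satisfies $\cY(X)\geq -4\pi n(\vol(K_X)/n!)^{1/n}$. There is no assumption on the fundamental group, on spin structures, or on the singularities of a minimal model. In particular, $\cY(X)\geq 0$ if $X$ is not of general type.
\end{abstract}
\maketitle

\section{Introduction}
Given a smooth complex projective variety $X$, it is natural to compare the birational invariants of $X$ with the scalar curvature of Riemannian metrics on the underlying manifold. The latter is measured by the Yamabe invariant $\cY(X)$. For surfaces, LeBrun \cite{L96,L99} proved that $\cY(X)>0$ if $\kappa(X)=-\infty$, and that $\cY(X)=-4\pi\sqrt{2\vol(K_X)}$ otherwise. In higher dimensions the upper bound in this formula has no analogue, because simply connected varieties of general type have $\cY\geq0$ by \cite{P00}. The lower bound still makes sense:

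\begin{question}\label{q}
Let $X$ be a smooth projective variety of dimension $n$.
\begin{enumerate}
\item If $\kappa(X)<n$, is $\cY(X)\geq0$?
\item More precisely, is $\cY(X)\geq-4\pi n\,(\vol(K_X)/n!)^{1/n}$?
\end{enumerate}
\end{question}

The second statement implies the first. To our knowledge both were open for every $n\geq3$. The answer is known to be positive in the following cases:
\begin{itemize}
\item $n\leq2$ (\cite{L96}, \cite{L99}; see \cite{AL21} for non-K\"ahler surfaces);
\item $n\geq3$ and $X$ is simply connected (\cite{P00});
\item $n\geq 3$, $\pi_1(X)$ is abelian, and the universal cover is not spin (\cite[Theorem 4.1]{BR02});
\item $K_X$ is nef, by the Aubin--Yau theorem (cf. \cite{CXZ26}, \cite{MZZ26}).
\end{itemize}

The difficulty is that minimal models are singular and are reached through flips. K\"ahler metrics with controlled scalar curvature can be lifted to smooth blow-ups and to resolutions of Fano type (\cite{BJT24}, \cite{SW26}, \cite{Sz24}). However, a metric on another birational model is not enough. To return to $X$ one needs surgeries of codimension at least three, and these cannot turn a non-spin manifold into a spin one.

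We will instead follow the twisted K\"ahler--Einstein metrics in the classes $K_X+tL$, where $L$ is ample and $t$ decreases. This is the continuity path of La Nave and Tian \cite{LT16}. Its metrics are incomplete and live on Zariski open subsets of $X$. We show that each of them can be closed up, with arbitrarily little additional negative scalar curvature, to a manifold bordant to $X$. To pass from $t_0$ to a smaller $t$, we go deep into the end of the new metric, reflect, come back to a fixed hypersurface, and reflect again into the filling already constructed at $t_0$. The first reflection is provided by the following result.

\begin{theorem}\label{reflect}
Let $Z$ be a compact non-collapsed RCD space of dimension $d\geq4$. Let $U\subset Z$ be an open subset on which $Z$ is a smooth Riemannian manifold, and assume $\cH^{d-3}(Z\setminus U)=0$. Then every compact domain $K\subset U$ lies in the interior of a compact domain $\Omega\subset U$ such that
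$$\int_{\Omega\setminus K}\Big(\frac{4(d-1)}{d-2}|\nabla\phi|^2+3\phi^2\Big)+2\int_{\partial\Omega}H\phi^2\geq0$$
for all $\phi\in C^\infty(\Omega)$. Here $H$ is the mean curvature of $\partial\Omega$.
\end{theorem}

With this theorem we answer Question \ref{q} in every dimension:

\begin{theorem}\label{main}
Let $X$ be a smooth complex projective variety of dimension $n$. Then
$$\cY(X)\geq-4\pi n\left(\frac{\vol(K_X)}{n!}\right)^{1/n}.$$
\end{theorem}

\begin{corollary}\label{sign}
If $X$ is not of general type, then $\cY(X)\geq0$. Equivalently, if a closed manifold has negative Yamabe invariant, then every projective complex structure on it is of general type.
\end{corollary}

We do not use abundance. The only input that we quote from recent preprints is the RCD property of singular twisted K\"ahler--Einstein metrics, stated as Theorem \ref{rcd}. Several ideas come from earlier work. Doubling along mean convex boundaries is due to Gromov and Lawson \cite{GL80}. The proof of Theorem \ref{reflect} uses Gromov's $\mu$-bubbles and his smoothing of mean convex sets \cite{G14,G23}, the shielding method of \cite{LUY24}, and a conformal blow-up along a thin set as in \cite{BW26}. Proposition \ref{thin} adapts arguments of Donaldson--Sun \cite{DS14} and Sz\'ekelyhidi \cite{Sz24}.

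The article is organized as follows. Section 2 collects the preliminaries. In Section 3 we prove Theorem \ref{reflect}. In Section 4 we approximate the metrics of the continuity path by metrics to which Theorem \ref{reflect} applies. In Section 5 we carry out the two reflections and prove Theorem \ref{main}.

\section{Preliminaries}
A {\em domain} is a closed submanifold of codimension zero with compact smooth boundary. It need not be connected. We write $\nu$ for its outward unit normal, and $H$ for the mean curvature of its boundary, which is positive for Euclidean balls. On a Riemannian $d$-manifold with scalar curvature $s$ we put
$$a=\frac{4(d-1)}{d-2},\qquad P_g=-a\Delta+s,\qquad Q_N(\phi)=\int_N\big(a|\nabla\phi|^2+s\phi^2\big).$$
For the metric $u^{4/(d-2)}g$, the mean curvature has the sign of $2H+a\partial_\nu\log u$. If $N$ is compact and $u>0$, then integration by parts gives
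\begin{equation}\label{ground}
Q_N(\phi)\geq\int_N\frac{P_gu}{u}\phi^2+a\int_{\partial N}(\partial_\nu\log u)\phi^2 .
\end{equation}
The {\em Yamabe invariant} of a closed connected manifold is
$$\cY(M)=\sup_g\ \inf_{\phi\neq0}\ Q_M(\phi)/\|\phi\|^2_{2d/(d-2)}.$$

Theorem \ref{main} holds for $n=1$ by Gauss--Bonnet and for $n=2$ by \cite{L96,L99}. So we fix a smooth projective variety $X$ of dimension $n\geq3$, and outside Section 3 we have $d=2n$. For a K\"ahler form $\omega$, the volume form is $\omega^n/n!$, and $s=2\tr_\omega\Ric(\omega)$ and $\Delta=2\tr_\omega\ddb$.

\begin{definition}
Let $N$ be a compact Riemannian $2n$-manifold, possibly with boundary. The {\em cost} $c(N)$ is the infimum of $\int_NW^n$ over all bounded measurable $W\geq0$ such that $Q_N(\phi)+\int_NW\phi^2\geq0$ for all $\phi\in C^\infty(N)$.
\end{definition}

No boundary condition is imposed on $\phi$. Hence $c$ is subadditive when $N$ is cut along hypersurfaces. If $s\geq-C$ with $C\geq 0$, then $c(N)\leq C^n\Vol(N)$.

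\begin{lemma}\label{corner}
Let $N$ be obtained from compact Riemannian manifolds $N_i$ by isometrically identifying some boundary components. Let $\Gamma\subset N$ be the resulting hypersurface, and let $H_1,H_2$ be the mean curvatures of its two sides. Suppose that $W\geq0$ is bounded and that
$$\sum_iQ_{N_i}(\phi)+2\int_\Gamma(H_1+H_2)\phi^2+\int_NW\phi^2\geq0\qquad\text{for all }\phi.$$
Then for every $\varepsilon>0$ there is a smooth metric on $N$, unchanged outside an arbitrarily small neighbourhood of $\Gamma$, with $c(N)\leq\int_NW^n+\varepsilon$.
\end{lemma}
\begin{proof}
Near $\Gamma$ the metric is $dr^2+\gamma_r$, and $\tr_\gamma\gamma'$ jumps by $-2(H_1+H_2)$ at $r=0$. Mollify $\gamma_r$ in $r$ as in \cite[Section 3]{Mi02}. The new metrics converge uniformly to the old one. Since $s=-\tr_\gamma\gamma''+O(1)$, their scalar curvature on the shrinking collar is a bounded function plus $2(H_1+H_2)$ times an approximate delta function. So their forms $Q_N$ converge, in the norm of quadratic forms on $H^1(N)$, to the sum of the first two terms above. After adding a small positive constant to $W$, the limit form is coercive on $H^1(N)$. The lemma follows.
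\end{proof}

An {\em $X$-structure} on a manifold $M$ is a map $f:M\to X$ together with a stable isomorphism between $TM$ and $f^*TX$. Domains of $X$ carry a tautological $X$-structure. We call a closed $2n$-manifold with an $X$-structure {\em admissible} if it is bordant to $X$ through a manifold with an $X$-structure.

\begin{proposition}\label{surgery}
If $M$ is admissible, then $\cY(X)\geq-c(M,g)^{1/n}$ for every metric $g$ on $M$.
\end{proposition}
\begin{proof}
By H\"older's inequality, each component satisfies $\cY(M_k)\geq-c(M_k)^{1/n}$. By Kobayashi's inequality \cite{Ko87}, the connected sum $M'$ of the components satisfies $\cY(M')\geq-c(M)^{1/n}$. The structure map of $X$ is the identity, so it is $2$-connected, and $2n\geq5$. Hence $X$ is obtained from $M'$ by surgeries of codimension at least three (\cite{Kr99}; see also \cite{EF21}). By \cite{PY99}, such surgeries do not decrease $\min\{\cY,0\}$.
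\end{proof}

Next we recall the regularity theory for perimeter (\cite[Part III]{Ma12}, \cite{BM82}). Let $I\subset O$ be closed sets with disjoint compact boundaries. Assume that $I$ is a domain, and that near $\partial O$ the complement of $O$ is a union of balls of a fixed radius. For a smooth function $h$, the functional $\Per(E)+\int_Eh$ has a minimizer $A$ among the sets $I\subset E\subset O$, provided that $O\setminus I$ is relatively compact. It is a $\Lambda$-minimizer of perimeter, and its closed representative has the following properties.
\begin{enumerate}
\item[(P1)] At every point of $\partial A$, the perimeter in a small ball of radius $r$ is at least $cr^{d-1}$. The constants depend only on the metric, on $\sup|h|$ and on the obstacles near that point.
\item[(P2)] Outside a closed $\cH^{d-1}$-null singular set, $\partial A$ is a $W^{2,p}_{\rm loc}$ hypersurface for all $p<\infty$. A point at which a ball touches $\partial A$ from either side is regular.
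\item[(P3)] On the regular part, $H\geq-h$ a.e. away from $\partial O$, and $H\leq-h$ a.e. away from $\partial I$. Away from both obstacles the regular part is smooth.
\end{enumerate}

On a compact non-collapsed RCD space of dimension $d$, small balls have volume comparable to $r^d$, and tangent cones are metric cones \cite{DG18}. The Poincar\'e and Sobolev inequalities and two-sided Gaussian heat kernel bounds hold \cite{JLZ16}. Functions with bounded Laplacian are locally Lipschitz, with scale-invariant estimates \cite{J14}, and harmonic functions are stable under convergence of spaces \cite{AH18}. Our examples come from the following theorem of Guo--Song--Sturm. We quote it in the form of \cite[Lemma 3.1]{FS26} with empty boundary. That $\omega$ is a K\"ahler current is proved in \cite{CCH25}.

\begin{theorem}\label{rcd}
Let $V$ be a projective klt variety with a smooth K\"ahler form $\alpha$. Let $\omega=\alpha+\ddb v$, where $v$ is bounded and $\alpha$-psh. Suppose that $\omega$ is a smooth K\"ahler metric on $V_{\rm reg}$ with $\Ric(\omega)=-\omega+\tau$, where $\tau$ is a smooth semipositive form on $V$. Then $\omega\geq c\alpha$ for some $c>0$, and the metric completion of $(V_{\rm reg},\omega)$ is a compact non-collapsed RCD space homeomorphic to $V$.
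\end{theorem}

The next lemma is a standard consequence of Savin's small perturbation theorem \cite{Sa07} and the Schauder estimates.

\begin{lemma}\label{savin}
Let $u_i,u$ be smooth strictly psh functions on a ball of $\mathbb C^n$, with $\det(u_i)_{j\bar k}=e^{Au_i+F_i}$ and $\det u_{j\bar k}=e^{Au+F}$ for a constant $A>0$. If $F_i\to F$ smoothly and $u_i\to u$ uniformly, then $u_i\to u$ in $C^\infty_{\rm loc}$.
\end{lemma}

Finally we set up the continuity path. Fix an ample divisor $L$ and a K\"ahler form $\omega_X\in2\pi c_1(L)$. Put
$$\theta_t=-\Ric(\omega_X)+t\omega_X,\qquad t_{\min}=\inf\{t>0\mid K_X+tL\text{ is big}\}.$$
For $t>t_{\min}$ let $U_t=X\setminus\mathbf B_+(K_X+tL)$. These open sets increase with $t$.

By \cite{BCHM10}, $K_X+tL$ has an ample model $X\dashrightarrow V_t$. It identifies $U_t$ with an open subset of $V_t$ whose complement has codimension at least two (cf. \cite[Proposition 2.3]{BBP13}). By \cite[Section 4]{EGZ09}, applied on a common resolution, there is a $\theta_t$-psh function $\varphi_t$ with minimal singularities, smooth on $U_t$, such that
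$$\omega_t:=\theta_t+\ddb\varphi_t\quad\text{satisfies}\quad\omega_t^n=e^{\varphi_t}\omega_X^n\ \text{ on }U_t .$$
Moreover $\omega_t$ has bounded local potentials on $V_t$. We have $\Ric(\omega_t)=-\omega_t+t\omega_X$. Thus the associated Riemannian metric $g_t$ satisfies
\begin{equation}\label{path}
s_{g_t}\geq-2n,\qquad\Vol(U_t,g_t)=\frac{(2\pi)^n}{n!}\vol(K_X+tL).
\end{equation}

\begin{proposition}\label{cont}
Let $t_0>t_{\min}$. There is $t_1\in(t_{\min},t_0)$ such that:
\begin{enumerate}
\item $U_t=U_{t_0}$ for all $t\in[t_1,t_0]$;
\item $V:=V_t$ is independent of $t\in(t_1,t_0)$, and $V$ is klt;
\item $\varphi_t\to\varphi_{t_0}$ in $C^\infty_{\rm loc}(U_{t_0})$ as $t\to t_0$ from either side.
\end{enumerate}
\end{proposition}
\begin{proof}
The augmented base locus does not change when a small ample class is subtracted, which gives (1). By the finiteness of ample models \cite[Corollary 1.1.5]{BCHM10}, $V_t$ is constant on some interval $(t_1,t_0)$. Then $K_V+tL_V$ is $\mathbb R$-Cartier for all these $t$, so $K_V$ is $\mathbb Q$-Cartier. As $V$ underlies a klt pair, it is klt.

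The function $\varphi_t$ is the largest subsolution of its equation \cite[Section 6.1]{BEGZ10}. Since $\theta_t$ is affine and increasing in $t$, and $\log\det$ is concave, $\varphi_t$ is increasing and concave in $t$. It is locally bounded on $U_{t_0}$ for $t\geq t_1$. Hence $\varphi_t\to\varphi_{t_0}$ locally uniformly there, and Lemma \ref{savin} gives (3).
\end{proof}

\section{Reflecting hypersurfaces around sets of small dimension}
In this section we prove Theorem \ref{reflect}. The hypersurface comes from a $\mu$-bubble, which may be singular when $d\geq8$. So we begin with a smoothing lemma, in the spirit of \cite{G14} and \cite{W87}.

\begin{lemma}\label{smooth}
Let $A$ be the closure of an open subset of a Riemannian manifold, with compact boundary $\partial A=R\sqcup S$. Assume that:
\begin{enumerate}
\item $S$ is closed, and no ball contained in $A$ touches $S$;
\item $R$ is a $W^{2,p}_{\rm loc}$ hypersurface for all $p<\infty$, with $A$ on one side, and it is smooth outside a compact subset of $R$;
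\item $H\geq c>0$ a.e. on $R$.
\end{enumerate}
Then there are domains $A_j$ with $H>0$ which agree with $A$ outside the $1/j$-neighbourhood of $\partial A$, and such that $\partial A_j\to\partial A$ in $C^1$ near every point of $R$.
\end{lemma}
\begin{proof}
Write the non-smooth part of $R$ as a graph and mollify it at scale $\varepsilon$. The mean curvature operator is quasilinear, so the lower bound for $H$ changes by $o(1)+O(\varepsilon^{\alpha-(d-1)/p})$, where $\alpha<1$ and $p<\infty$ are arbitrary. After decreasing $c$, we may therefore assume that $R$ is smooth.

Let $r$ be the distance to $\partial A$, and let $x$ be an interior point of $A$ with $r(x)$ small. A nearest point $y\in\partial A$ lies in $R$. Bend $R$ slightly outwards near $y$, keeping its tangent plane at $y$, and let $r_x$ be the distance to the bent piece. Then $r_x$ is smooth near $x$, and $r_x\geq r$ with equality at $x$. By the Riccati equation,
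$$\Hess r_x\leq C/r,\qquad\Delta r_x\leq-c/2\qquad\text{at }x .$$
Let $\lambda_i$ be the eigenvalues of $\Hess r_x$ on $(\nabla r_x)^\perp$. Let $\Pi\subset T_x$ be a hyperplane, let $e_i$ be the corresponding components of its unit normal, and put $\sigma^2=\sum e_i^2=|\nabla^\Pi r_x|^2$. Then
$$\tr_\Pi\Hess r_x=(1-\sigma^2)\Delta r_x+\sum_i\lambda_i(\sigma^2-e_i^2)\leq-\frac c2(1-\sigma^2)+\frac{C'\sigma^2}{r}.$$
Take $N>C'$ and put $f=r^{-N}$. On a shell $\{r_0/2\leq r\leq2r_0\}$ with $r_0$ small, $f$ is semiconvex, and it satisfies $\tr_\Pi\Hess f\geq c'>0$ for all hyperplanes $\Pi$ in the sense of support functions.

The Riemannian convolution $f_\varepsilon$ is locally an average of functions $f\circ F$, where the diffeomorphisms $F$ tend to the identity in $C^2$. On each hyperplane, $\Hess f$ has eigenvalues bounded below and trace at least $c'$. Hence $\tr_\Pi\Hess f_\varepsilon\geq c'/2$ for small $\varepsilon$. A regular level set of $f_\varepsilon$ near $\{r=r_0\}$ therefore bounds a domain with $H>0$. Near a point of $R$ the vector $\nabla r$ is close to the inner normal, so this level set is $C^1$-close to $R$ there. Now let $r_0\to0$.
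\end{proof}

\begin{lemma}\label{shield}
Let $K\subset{\rm int}\,M$ be compact domains in a Riemannian $d$-manifold. Let $B>0$ be continuous on $M$. Let $h\geq0$ be smooth, with $h=0$ near $K$ and $h>|H|$ on $\partial M$. Assume
\begin{equation}\label{band}
B+\frac d{d-1}h^2-2|\nabla h|>0\quad\text{on }M.
\end{equation}
Then there is a domain $\Omega\subset M$ with $K\subset{\rm int}\,\Omega$ such that, for all $\phi$,
$$\int_{\Omega\setminus K}\big(a|\nabla\phi|^2+B\phi^2\big)+2\int_{\partial\Omega}H\phi^2\geq0.$$
\end{lemma}
\begin{proof}
{\em Step 1: the $\mu$-bubble.} Choose a slightly larger domain $K'\supset K$ such that $h=0$ near $K'$. Choose a smooth $h_0\geq0$ with $hh_0=0$ and $h_0>|H|$ on $\partial K'$. Let $A$ minimize
$$\cF(E)=\Per(E)+\int_E(h-h_0),\qquad K'\subset E\subset M .$$
By (P2), (P3) and the maximum principle, $\partial A$ touches neither obstacle. So its regular part is smooth, with $H=h_0-h$.

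For small $\delta>0$ let $A_\delta$ be the set of points of $A$ at distance at least $\delta$ from $\partial A$. Below, constants $C$ do not depend on $\delta$. By (P2), nearest points on $\partial A$ are regular. As in Lemma \ref{smooth}, it follows that $A_\delta$ is supported from outside, at each boundary point, by a smooth hypersurface with $H\geq-h-C\delta$. The normal exponential map of the regular part gives $\Vol(A\setminus A_\delta)\leq\delta(1+C\delta)\Per(A)$. By the coarea formula, $\cF(A_\delta)\to\cF(A)$ along a sequence $\delta\to0$. We only use such $\delta$.

{\em Step 2: moving the singularities to the mean convex part.} Let $A'$ minimize
$$\cF'(E)=\Per(E)-\int_E(h_0+\delta),\qquad K'\subset E\subset A_\delta.$$
Since $\cF(E)-\cF'(E)=\int_E(h+\delta)$ increases with $E$, we have $\cF(A')\leq\cF(A_\delta)$. Hence
$$e:=\cF(A')-\cF(A)\longrightarrow0\qquad\text{as }\delta\to0.$$
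Again $\partial A'$ does not touch $K'$. Every point of the compact contact set $\cC=\partial A'\cap\partial A_\delta$ has an exterior tangent ball, so it is regular. By (P3) and Step 1,
\begin{equation}\label{HA}
H\geq\delta\ \text{ off }\cC,\qquad H\geq-h-C\delta\ \text{ a.e. on }\cC.
\end{equation}

{\em Step 3: a trace inequality on $A'$.} Let $f\geq0$ be in $W^{1,1}({\rm int}\,A')$, be $C^1$ up to the regular boundary, and vanish on $K'$. Compare $A'$ with $A'\setminus\{f>\ell\}$, first for $\cF'$ and then for $\cF$. For a.e. $\ell>0$ we obtain
\begin{align*}
|\partial A'\cap\{f>\ell\}|&\leq|A'\cap\{f=\ell\}|+C\Vol(A'\cap\{f>\ell\}),\\
|\partial A'\cap\{f>\ell\}|&\leq|A'\cap\{f=\ell\}|-\int_{A'\cap\{f>\ell\}}(h-h_0)+e .
\end{align*}
Put $\|f\|=\int_{A'}(|\nabla f|+f)$. Integrating the first inequality gives $\int_{\partial A'}f\leq C\|f\|$. Thus the extension of $f$ by zero has BV norm at most $C\|f\|$, and so $\|f\|_{d/(d-1)}\leq C\|f\|$. If $\|f\|=1$, this gives $\int(f-T)_+\leq CT^{-1/(d-1)}$. Integrate the second inequality over $\ell\leq T$ and the first over $\ell>T$. The total error is at most $eT+CT^{-1/(d-1)}$. Choosing $T$ suitably and using homogeneity, we get
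\begin{equation}\label{trace}
\int_{\partial A'}f+\int_{A'}(h-h_0)f\leq\int_{A'}|\nabla f|+\varepsilon_\delta\|f\|,\qquad\varepsilon_\delta\to0 .
\end{equation}
Apply \eqref{trace} to $f=h\phi^2$. For $0<a'<a$ we find
$$2\int_{\partial A'}h\phi^2\leq\int_{A'\setminus K}\Big(a'|\nabla\phi|^2+\big(2|\nabla h|-(2-\tfrac4{a'})h^2\big)\phi^2\Big)+C\varepsilon_\delta\|\phi\|_{H^1}^2 ,$$
where the norm is taken on $A'\setminus K$. Note that $2-4/a=d/(d-1)$. Fix a cut-off function $\chi_1$ which vanishes on $K'$ and equals $1$ near $\partial A$. Then $\int_{\partial A'}\chi_1\phi^2\leq C\|\phi\|_{H^1}^2$. Choose $a'$ close to $a$ and use \eqref{band}. For any given $C_1$, if $\delta$ is small enough, then
\begin{equation}\label{coer}
\int_{A'\setminus K}\big(a|\nabla\phi|^2+B\phi^2\big)-2\int_{\partial A'}\chi_1(h+C_1\delta)\phi^2\geq c\|\phi\|^2_{H^1}
\end{equation}
with $c>0$. By density, this holds for all $\phi\in H^1({\rm int}\,A'\setminus K)$, with traces taken on the regular boundary. We take $C_1=C+2$, with $C$ as in \eqref{HA}, and fix such a $\delta$.

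{\em Step 4: smoothing.} Let $0\leq\chi_0\leq1$ be a cut-off function which equals $1$ near $\cC$. Let $\chi\leq\chi_1$ be a cut-off function which equals $1$ near the support of $\chi_0$. We choose both supports disjoint from the singular set of $\partial A'$. There is a smooth function $w$, supported in the support of $\chi_0$, such that on $\partial A'$
$$\big|(d-1)\partial_\nu w-\chi_0\,(h+(C+1)\delta)\big|<\delta/2 .$$
Indeed, multiply $\chi_0\,(h+(C+1)\delta)/(d-1)$ by a smooth $C^1$-approximation of a defining function with unit normal derivative. By \eqref{HA}, the mean curvature of $\partial A'$ in the metric $e^{2w}g$ has a positive lower bound. Apply Lemma \ref{smooth} in this metric. For large $j$, the resulting domains $\Omega_j$ satisfy $H\geq-\chi(h+C_1\delta)$ in the metric $g$.

Suppose that the desired inequality fails on infinitely many $\Omega_j$, for functions $\phi_j$. Since $B>0$, we may normalize $\int_{\partial\Omega_j}\chi\phi_j^2=1$, and then the $\phi_j$ are bounded in $H^1(\Omega_j\setminus K)$. A subsequence converges weakly on compact sets to some $\phi\in H^1({\rm int}\,A'\setminus K)$. The boundaries converge in $C^1$ near the support of $\chi$, so the traces converge strongly there. Hence $\phi\neq0$, and the left side of \eqref{coer} is at most zero. This is a contradiction.
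\end{proof}

\begin{proof}[Proof of Theorem \ref{reflect}]
We may assume that $\Sigma=Z\setminus U$ is non-empty. For each $\ell\geq1$, cover $\Sigma$ by finitely many balls $B(p_i,r_i)$ with $p_i\in\Sigma$ and $\sum r_i^{d-3}\leq2^{-\ell}$. Let $\mathcal G$ be the kernel of $(1-\Delta)^{-1}$ on $Z$. The heat kernel bounds give $\mathcal G(p,x)\geq c\,{\rm dist}(p,x)^{2-d}$. Summing over the balls of all these covers, put
$$\Phi_0=\sum_ir_i^{d-3}\,\mathcal G(p_i,\cdot).$$
The series converges in $L^1$. So $\Phi_0$ is smooth on $U$, and $\Delta\Phi_0=\Phi_0$ there. Let $\chi$ be a cut-off function which vanishes near $K$ and equals $1$ outside a compact subset of $U$. For small $\eta>0$, the function $\Phi=1+\eta\chi\Phi_0$ satisfies $\Delta\Phi\leq\Phi$.

The metric $\Phi^2g$ is complete on $U$. Indeed, a divergent path of finite $g$-length converges to a point of $\Sigma$. For every large $\ell$ it crosses an annulus $B(p_i,2r_i)\setminus B(p_i,r_i)$ of the $\ell$-th cover. The $i$-th term of $\Phi_0$ is at least $c/r_i$ on this annulus, so the $\Phi^2g$-length of the path is infinite. Consequently there is a smooth exhaustion function $\varrho$ on $U$ with $|\nabla\varrho|\leq\Phi$ and $\varrho<0$ on $K$.

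Put $\beta=4/a=(d-2)/(d-1)$ and $u=\Phi^{\beta/2}$, and let
$$g'=u^{4/(d-2)}g=\Phi^{2/(d-1)}g.$$
Under the substitution $\phi=u\phi'$, the form in the theorem becomes the form of Lemma \ref{shield} for $g'$, with
$$B=\Phi^{-\frac2{d-1}}\Big(3-\frac{a\Delta u}u\Big)\geq\Phi^{-\frac2{d-1}}\big(1+(2-\beta)|\nabla\log\Phi|^2\big).$$
We look for $h$ of the form $\Phi^\beta k(\varrho)$ with $k,k'\geq0$. Since $d/(d-1)=2-\beta$,
\begin{align*}
\Phi^{\frac2{d-1}}\Big(&B+\frac d{d-1}h^2-2|\nabla h|_{g'}\Big)\\
&\geq1+(2-\beta)\big(|\nabla\log\Phi|^2+\Phi^2k^2\big)-2\beta\Phi k|\nabla\log\Phi|-2\Phi^2k'\\
&\geq1+2\Phi^2\Big(\frac{k^2}{d-1}-k'\Big).
\end{align*}
Let $R$ be a large regular value of $\varrho$. Set $k=0$ on $(-\infty,0]$ and $k(x)=(d-1)/(R-x)$ on $[1,R)$, and interpolate on $[0,1]$ with $k'=O(1/R)$. Then the last expression is positive. Moreover $h\to\infty$ as $\varrho\to R$. So Lemma \ref{shield} applies to $M=\{\varrho\leq R'\}$ for $R'$ slightly less than $R$.
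\end{proof}

\section{Approximation of the continuity path via smooth twisting forms}
In this section we fix $t_1<t_0$ and $V$ as in Proposition \ref{cont}. We put $U=U_{t_0}$ and $\Sigma=V\setminus U$, and we assume $U\neq X$. We first construct the hypersurface for the second reflection. We then approximate $g_t$ by metrics which admit the first one.

Choose a modification $\hat X\to X$, isomorphic over $U$, such that $D=\sum D_i=\hat X\setminus U$ is a simple normal crossing divisor and the pull-back of $K_X+t_1L$ is an ample class plus $\sum d_iD_i$ with all $d_i>0$. Let $s_i$ define $D_i$, and choose hermitian metrics such that $\lambda:=-\sum\log|s_i|^2\geq1$. For a suitable smooth function $\rho_0$ on $\hat X$ and a small $\varepsilon>0$, put
$$\rho=\rho_0+\sum d_i\log|s_i|^2+\varepsilon\sum|s_i| .$$
Then $\hat\omega=\theta_{t_1}+\ddb\rho$ is a K\"ahler metric on $U$ with cone angle $\pi$ along $D$. In particular $\hat\omega^n\geq ce^{\lambda/2}\omega_X^n$.

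\begin{lemma}\label{G}
Let $t\in[t_1,t_0]$. Let $\omega=\theta_t+\ddb\varphi$ be a K\"ahler metric on $U$ with $|\varphi-\varphi_t|\leq C_0$ and $\omega^n\leq C_0\omega_X^n$. Put $G=\varphi-\rho$. There is a constant $C$, depending on $C_0$ but not on $t$ or $\varphi$, such that
$$C^{-1}\lambda-C\leq G\leq C\lambda,\qquad\Delta G\leq2n-C^{-1}e^{\lambda/2n},$$
and for $T\geq1$,
$$\int_{\{G<T\}}|\nabla G|^2\leq CT,\qquad\Vol(\{G\geq T\})\leq Ce^{-T/C}.$$
\end{lemma}
\begin{proof}
For small $c>0$ the function $\rho+c\lambda$ is $\theta_{t_1}$-psh. Hence $\rho+c\lambda-C\leq\varphi_{t_1}\leq\varphi_t\leq C$, which gives the first estimate and then the last one. By the arithmetic-geometric mean inequality,
$$\tfrac12\Delta G\leq n-\tr_\omega\hat\omega\leq n-n(\hat\omega^n/\omega^n)^{1/n}.$$
Finally, $\int_{\{G<T\}}|\nabla G|^2=\int(T-G)_+\Delta G\leq CT$.
\end{proof}

In particular $-\Delta G/G\to+\infty$ uniformly at infinity in $U$. Also, the functions $\chi(G/T)$ give compactly supported cut-off functions which tend to $1$ and whose energies tend to $0$. We write $G_t=\varphi_t-\rho$.

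\begin{lemma}\label{outer}
There is a domain $E\subset U$, with $U\setminus E$ relatively compact in $U$, such that:
\begin{enumerate}
\item for all $t\in[t_1,t_0]$ we have $G_t>0$, $\Delta_{g_t}G_t<0$ and $P_{g_t}G_t>0$ on $E$;
\item $2H+a\partial_\nu\log G_{t_0}>0$ on $\partial E$, for the metric $g_{t_0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $G=G_{t_0}$. By Lemma \ref{G} and \eqref{path}, (1) holds on $O=\{G\geq T_0\}$ for a large regular value $T_0$. We work with the metric $G^{4/(d-2)}g_{t_0}$, in which $O$ has finite volume. By Lemma \ref{G}, the coarea formula and the Cauchy--Schwarz inequality, there are regular values $T\to\infty$ for which the area of $\{G=T\}$ in this metric tends to zero.

Let $A$ minimize $\Per-c\Vol$ among the sets between $\{G\geq T\}$ and $O$. If $T$ is large and $c>0$ is small, then $\Per(A)$ is as small as we like. By (P1), $\partial A$ does not meet $\partial O$. So $H\geq c$ by (P3), and Lemma \ref{smooth} gives $E$.
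\end{proof}

The twisting form $t\omega_X$ is singular on $V$, so Theorem \ref{rcd} does not apply to $\omega_t$. We smooth it at the price of a worse Ricci bound on a set of small volume.

\begin{lemma}\label{approx}
Let $t\in(t_1,t_0)$ be rational. There are an integer $A\geq1$ and K\"ahler metrics $\omega_{t,j}=\theta_t+\ddb\varphi_{t,j}$ on $U$ such that:
\begin{enumerate}
\item $A\omega_{t,j}$ satisfies the assumptions of Theorem \ref{rcd} on $V$;
\item $\varphi_{t,j}\to\varphi_t$ in $C^\infty_{\rm loc}(U)$, and $\omega_{t,j}$ has the same volume as $\omega_t$;
\item $|\varphi_{t,j}-\varphi_t|\leq C_0$ and $\omega_{t,j}^n\leq C_0\omega_X^n$, with $C_0$ independent of $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\omega_t=\alpha+\ddb v$ on $V$, where $\alpha$ is a smooth K\"ahler form and $v$ is bounded. Let $\mu$ be the measure defined by a smooth hermitian metric on $K_V$, and let $\kappa$ be the curvature of that metric. For a large integer $A$, the form $\vartheta=A\alpha-\kappa$ is K\"ahler, and its class is $2\pi$ times a rational class. Define $\psi$ on $U$ by $\omega_t^n=e^{Av-\psi}\mu$. Then
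$$\vartheta+\ddb\psi=(A-1)\omega_t+t\omega_X\geq0.$$
Since $V$ is normal and $\Sigma$ has codimension at least two, $\psi$ extends to a $\vartheta$-psh function on $V$. By \cite[Corollary 1.2]{CGZ13}, it is the decreasing limit of smooth $\vartheta$-psh functions $\psi'_k$.

Let $\varrho\leq0$ be both $\alpha$-psh and $\vartheta$-psh, smooth on $U$, with logarithmic poles along $\Sigma$. Let $\psi_j$ be the regularized maximum, with parameter $j^{-1/2}/8$, of
$$\psi'_{k_j}\qquad\text{and}\qquad(1-1/j)\psi+\varrho/j+j^{-1/2}.$$
It equals the first function near $\Sigma$, so it is smooth and $\vartheta$-psh on $V$. Also $\psi\leq\psi_j\leq C$. If $k_j$ grows fast enough, then by Dini's theorem $\psi_j$ eventually equals the second function on any compact subset of $U$. Hence $\psi_j\to\psi$ in $C^\infty_{\rm loc}(U)$.

By \cite{EGZ09} there is a bounded $\alpha$-psh function $v_j$, smooth on $V_{\rm reg}$, with
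$$\omega_{t,j}^n=e^{Av_j-\psi_j}\mu,\qquad\omega_{t,j}=\alpha+\ddb v_j .$$
Then $\Ric(\omega_{t,j})=-A\omega_{t,j}+\vartheta+\ddb\psi_j$, which proves (1).

Let $v',v''$ be bounded solutions for weights $\psi',\psi''$, all smooth on $U$. The function $(1-\varepsilon)v'+\varepsilon\varrho-v''$ attains its maximum at a point $x\in U$, and there
$$A(v'-v'')(x)\leq(\psi'-\psi'')(x)-n\log(1-\varepsilon).$$
Letting $\varepsilon\to0$, we see that $\psi'\leq\psi''$ implies $v'\leq v''$. Hence $v\leq v_j\leq C$. Now take $v'=v_j$ and $v''=v$. For fixed $\varepsilon$, the point $x$ stays in a compact subset of $U$ independent of $j$. Letting $j\to\infty$ and then $\varepsilon\to0$, we get $v_j\to v$ locally uniformly on $U$. Put $\varphi_{t,j}=\varphi_t+v_j-v$. Then (3) holds, and (2) follows from Lemma \ref{savin} and the boundedness of the potentials.
\end{proof}

\begin{proposition}\label{thin}
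In the metric completion $V$ of $\omega_{t,j}$ we have $\cH^{2n-3}(\Sigma)=0$.
\end{proposition}
\begin{proof}
Let $\omega$ be a multiple of $\omega_{t,j}$ which is the curvature of a hermitian metric, with bounded local weights, on an ample line bundle $\cL$ on $V$. By Theorem \ref{rcd}, $\omega$ dominates a K\"ahler form, so $|\Ric(\omega)|$ is bounded on $U$.

{\em Step 1: estimates for sections.} By the cut-off functions after Lemma \ref{G}, differential inequalities on $U$ for bounded functions extend weakly across $\Sigma$. Thus local holomorphic functions and the local weights of $\cL$ have bounded Laplacian on the RCD space $V$, so they are locally Lipschitz. Hence $|\sigma|$ and $|\nabla\sigma|$ are bounded for $\sigma\in H^0(V,\cL^m)$. By the Bochner formula, both satisfy $\Delta u\geq-Cmu$ (cf. \cite[Proposition 2.1]{DS14}). Moser iteration gives
\begin{equation}\label{moser}
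\sup|\sigma|^2\leq Cm^n\|\sigma\|_{L^2}^2,\qquad\sup|\nabla\sigma|^2\leq Cm^{n+1}\|\sigma\|_{L^2}^2.
\end{equation}

{\em Step 2: counting.} Let $\Sigma_{m,k}$ be the set of $p\in\Sigma$ for which some $\sigma\in H^0(V,\cL^m)$ has $\|\sigma\|_{L^2}\leq1$ and $|\sigma(p)|^2\geq m^n/k$. We may take $\sigma$ in the orthogonal complement $\mathcal W$ of the sections vanishing on $\Sigma$. By \eqref{moser}, the Bergman density of $\mathcal W$ is then at least $m^n/4k$ on a ball of radius $c_km^{-1/2}$ about $p$. This density has integral
$$\dim\mathcal W\leq h^0(\Sigma,\cL^m)\leq Cm^{n-2}.$$
So $\Sigma_{m,k}$ is covered by $C_km^{n-2}$ balls of radius $m^{-1/2}$, and its $(2n-3)$-dimensional Hausdorff content is at most $C_km^{-1/2}$. These bounds are summable along $m=q4^i$ for each fixed $q$. It therefore suffices to prove the following claim: for every $p\in\Sigma$ there are integers $q,k$ such that $p\in\Sigma_{q4^i,k}$ for infinitely many $i$.

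{\em Step 3: a good tangent cone.} Let $f\not\equiv0$ be holomorphic near $p$ and vanish on $\Sigma$. Put $M(r)=\sup_{B(p,r)}|f|$. Since $\omega^n\leq C\omega_X^n$, a small negative power of $|f|$ is integrable near $p$. Together with $\Vol B(p,r)\geq cr^{2n}$, this shows that $2^{iN}M(2^{-i})\to\infty$ for some $N$. Consider the infinitely many $i$ at which this sequence exceeds all its earlier terms. Along a subsequence of them, $(V,4^i\omega,p)$ converges to a metric cone $Y$, and $f/M(2^{-i})$ converges locally uniformly to a harmonic function $f_\infty\not\equiv0$.

By separation of variables, suitably normalized blow-ups of $f_\infty$ at the vertex converge to its lowest homogeneous component. After a diagonal argument with dyadic scales, we may therefore assume that $f_\infty$ is homogeneous, and that it is a limit of constant multiples $f_i$ of $f$.

Every point of $\{f_\infty\neq0\}$ has a neighbourhood which is a limit of non-collapsed smooth balls in $U$ with Ricci curvature tending to zero. By \cite{A90} and \cite{CN15}, outside a relatively closed subset of dimension at most $2n-4$, the limit is a smooth K\"ahler manifold $Y^\circ$, and the convergence there is $C^{1,\alpha}$. The set $Y^\circ$ is invariant under dilations, and its K\"ahler form is $\ddb(r^2/2)$.

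We check that $Y\setminus Y^\circ$ has zero capacity. Only $\{f_\infty=0\}$ needs an argument. On a fixed large ball, choose $b$ with $\log|f_i|\leq b-1$. The functions $b-\max\{\log|f_i|,-T\}$ are positive and superharmonic. By the Caccioppoli inequality, their logarithms have energy bounded independently of $i$ and $T$ on a smaller ball. Let $i\to\infty$ and then $T\to\infty$, and use the Poincar\'e inequality. We find that $w=\log(b-\log|f_\infty|)$ lies in $W^{1,2}$. The functions $(1-w/T)_+$ are the required cut-off functions.

{\em Step 4: a peak section.} We follow \cite[Section 3.2]{DS14}. Given $\varepsilon>0$, choose $\eta\in C_c^\infty(Y^\circ)$ with $0\leq\eta\leq1$ and
$$\int_Y\big(|\nabla\eta|^2+(1-\eta)^2\big)e^{-r^2/2}<\varepsilon^2 .$$
Choose a compact domain $Y_1$ in the link of $Y^\circ$ such that the interior of the cone over $Y_1$ contains the support of $\eta$. On this cone, the unitary connections of $\cL^{4^i}$ subconverge modulo gauge, locally uniformly. The limit is the tensor product of a flat connection and the standard connection which has a holomorphic section of norm $e^{-r^2/4}$.

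The group ${\rm Hom}(H_1(Y_1,\mathbb Z),U(1))$ is compact. So some power $q\geq1$ of the flat connection is given by an arbitrarily small closed one-form pulled back from $Y_1$. Dilate by $\sqrt q$, multiply the standard section by $\eta$, and transplant it to $U$. For $m=q4^i$ with $i$ large, we obtain a compactly supported smooth section $\sigma'$ of $\cL^m$ which satisfies, in the metric $m\omega$,
$$\|\sigma'\|\leq C,\qquad\|\bar\partial\sigma'\|\leq C\varepsilon,\qquad\big\||\sigma'|-e^{-{\rm dist}(p,\cdot)^2/4}\big\|_{L^2(B(p,1))}\leq C\varepsilon .$$
Here $C$ is independent of $\varepsilon$. The manifold $U$ carries a complete K\"ahler metric, and $m\omega+\Ric(\omega)\geq m\omega/2$. So the $L^2$ estimate \cite{D82} gives a holomorphic section $\sigma$ on $U$ with $\|\sigma-\sigma'\|\leq C\varepsilon$. It extends to $V$ by normality. By \eqref{moser}, $|\sigma|$ is uniformly Lipschitz for $m\omega$. Hence $|\sigma(p)|\geq1/2$ if $\varepsilon$ was chosen small enough. This proves the claim.
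\end{proof}

\section{Application to the Yamabe invariant}
We first make precise what it means to close up a metric.

\begin{definition}
Let $g$ be a Riemannian metric on an open subset $U\subset X$. We say that $g$ is {\em fillable} if for every compact $K\subset U$ and every $\varepsilon>0$ there are a compact domain $D$ with $K\subset D\subset U$, and an admissible Riemannian manifold $M=D\cup_{\partial D}N$, such that $c(N)<\varepsilon$ and such that near $D$ the metric is $g$ and the $X$-structure is tautological.
\end{definition}

\begin{lemma}\label{limit}
Let $g_i$ be fillable metrics on open sets $U_i\supset U$, with $s_{g_i}\geq-C$. Suppose that $g_i\to g$ in $C^2_{\rm loc}(U)$ and that $\Vol(U_i,g_i)\to\Vol(U,g)<\infty$. Then $g$ is fillable.
\end{lemma}
\begin{proof}
Choose compact domains $K\subset D\subset{\rm int}\,D'\subset U$ with $\Vol(U\setminus D,g)$ small. For large $i$, $\Vol(U_i\setminus D,g_i)$ is small too. Interpolate from $g$ to $g_i$ on $D'\setminus D$ by a fixed cut-off function. For large $i$ the result has $s\geq-C-1$. Take a filling $D_i\cup N_i$ of $g_i$ with $D_i\supset D'$ and $c(N_i)$ small. Then $N=(D_i\setminus{\rm int}\,D)\cup N_i$ has small cost.
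\end{proof}

\begin{proposition}\label{open}
If $g_{t_0}$ is fillable, then $g_t$ is fillable for every rational $t<t_0$ sufficiently close to $t_0$.
\end{proposition}
\begin{proof}
This is clear if $U_{t_0}=X$. Otherwise we use the notation of Section 4. Write $(g^0,G^0)=(g_{t_0},G_{t_0})$. Let $E$ be as in Lemma \ref{outer}, put $\Gamma=\partial E$, and fix a compact collar of $\Gamma$ in $E$.

Let $t<t_0$ be rational and close to $t_0$, and let $j$ be large. Let $g$ be the metric of $\omega_{t,j}$, and put $G=\varphi_{t,j}-\rho$. Then $s_g\geq-C$ with $C=2nA$, and
\begin{equation}\label{super}
G>0,\qquad\Delta_gG<0,\qquad P_gG>0\qquad\text{on }E.
\end{equation}
Indeed, by Lemma \ref{G} this holds outside a compact set independent of $j$. On that compact set it follows from Lemmas \ref{outer}(1) and \ref{approx}(2). By Lemma \ref{limit}, it suffices to show that $g$ is fillable.

By Proposition \ref{cont}(3), the pair $(g,G)$ is as $C^2$-close to $(g^0,G^0)$ on the collar as we like. Interpolating on the collar, we get a pair $(\tilde g,\tilde G)$ on $E$ with $P_{\tilde g}\tilde G>0$, which equals $(g^0,G^0)$ near $\Gamma$ and $(g,G)$ off the collar. This is the only restriction on $t$, and it does not involve the compact set $K$ or the number $\varepsilon$, which we now fix.

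Choose $T$ larger than $G$ and $G^0$ on $K$, on $U\setminus E$ and on the collar, and such that $2T$ is a regular value of both functions. Let $\chi$ be concave and non-decreasing, with $\chi(x)=x$ for $x\leq T$ and $\chi$ constant near $2T$. On $E_T=E\cap\{G\leq2T\}$ with the metric $\tilde g$, apply \eqref{ground} to $u=\chi(\tilde G)$. Where $G\leq T$ we have $P_{\tilde g}u>0$. Where $G\geq T$ we have $\Delta u\leq0$ by \eqref{super}, so $P_{\tilde g}u/u\geq-C$. By Lemma \ref{outer}(2),
\begin{equation}\label{sheet}
Q_{E_T}(\phi)+2\int_\Gamma H\phi^2\geq-C\int_{\{T\leq G\leq2T\}}\phi^2 .
\end{equation}
The same inequality, with $G^0$ in place of $G$, holds on $E_T^0=E\cap\{G^0\leq2T\}$ with the metric $g^0$.

Put $D=\{G\leq2T\}$. By Proposition \ref{thin} and Theorem \ref{reflect}, there is a compact domain $\Omega\supset D$ such that, for the metric $g$,
\begin{equation}\label{deep}
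Q_{\Omega\setminus D}(\phi)+2\int_{\partial\Omega}H\phi^2\geq-(C+3)\int_{\Omega\setminus D}\phi^2 .
\end{equation}
Since $g^0$ is fillable, there is an admissible $M^0=D^0\cup N^0$ with $D^0\supset\{G^0\leq2T\}$ and $c(N^0)<\varepsilon/2$. Put $F=\Omega\cap E$, so that $\partial F=\Gamma\sqcup\partial\Omega$, and define
$$M=(\Omega,g)\ \cup_{\partial\Omega}\ (F,\tilde g)\ \cup_\Gamma\ \big((D^0\cap E,g^0)\cup N^0\big).$$
Both gluings are isometric.

The manifold $M$ is obtained from $M^0$ by cutting along $\Gamma$ and inserting the double of $F$ along $\partial\Omega$. A bordism from $M^0$ to $M$ is given by attaching $F\times[-1,1]$ to $M^0\times[0,1]$ along a bicollar $\Gamma\times[-1,1]\subset M^0\times\{1\}$. Both pieces carry $X$-structures. On $\Gamma\times[-1,1]$ these are tautological up to a constant rotation of the two directions normal to $\Gamma$. So they glue, and we may choose the gluing so that the induced structure on $\Omega\subset M$ is tautological. Thus $M$ is admissible.

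Let $N=M\setminus{\rm int}\,D$, where $D$ lies in the first piece. Then $N$ consists of two copies of $\Omega\setminus D$, together with $E_T$, $E_T^0$, $D^0\cap\{G^0\geq2T\}$ and $N^0$. Add \eqref{deep} twice, \eqref{sheet} for $E_T$ and for $E_T^0$, and the evident inequalities on the last two pieces. The boundary terms on $\partial\Omega$ and $\Gamma$ are exactly those of Lemma \ref{corner}. So the hypothesis of that lemma holds with a function $W$ such that
$$\int_NW^n\leq2(C+3)^n\big(\Vol_g\{G\geq T\}+\Vol_{g^0}\{G^0\geq T\}\big)+\varepsilon/2 .$$
This is less than $\varepsilon$ if $T$ is large. Smoothing the two corners gives the required filling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal T$ be the set of $t>t_{\min}$ for which $g_t$ is fillable. It contains all large $t$, since then $U_t=X$. Suppose that $t_0=\inf\mathcal T>t_{\min}$. By Proposition \ref{cont}(3), \eqref{path}, the continuity of the volume function and Lemma \ref{limit}, we have $t_0\in\mathcal T$. This contradicts Proposition \ref{open}. Hence $\inf\mathcal T=t_{\min}$.

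For $t\in\mathcal T$ and $\varepsilon>0$, we obtain an admissible manifold $M$ with
$$c(M)\leq(2n)^n\Vol(U_t,g_t)+\varepsilon .$$
By Proposition \ref{surgery} and \eqref{path},
$$\cY(X)\geq-4\pi n\left(\frac{\vol(K_X+tL)}{n!}\right)^{1/n}.$$
Let $t\to t_{\min}$. If $t_{\min}=0$, the volume tends to $\vol(K_X)$. If $t_{\min}>0$, it tends to $0=\vol(K_X)$. This proves the theorem, and Corollary \ref{sign} is the case $\vol(K_X)=0$.
\end{proof}

\begin{remark}
If $K_X$ is ample, the lower bound in Theorem \ref{main} is the Yamabe constant of the K\"ahler--Einstein metric. Equality holds for curves and surfaces with $\kappa\geq0$. For $n\geq3$ the inequality can be strict, for instance for simply connected varieties of general type.
\end{remark}

\begin{remark}
We do not treat non-projective compact K\"ahler manifolds. Projectivity is used for the existence of the models $V_t$, in Theorem \ref{rcd}, in the regularization of Lemma \ref{approx}, and for the line bundle in Proposition \ref{thin}. The constructions of Sections 3 and 5 are purely Riemannian.
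\end{remark}

\end{document}
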